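\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\ga}{\mathbb{G}_a}
\newcommand{\hdr}{H^1_{\mathrm{dR}}}
\newcommand{\hrig}{H^1_{\mathrm{rig}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ww}{\mathfrak{w}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\htt}{ht}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
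\title{The rank of $p$-adic height pairings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A/\Q$ be an abelian variety of dimension $g$ and Mordell--Weil rank $r$. We show that its cyclotomic $p$-adic height pairing has rank at least $(r-g)/2$, so that it is non-zero as soon as $r>g$. This holds for splittings of the Hodge filtration given by eigenspaces of Frobenius, such as the unit root splitting. Bad reduction is allowed, and there is a bound for each eigenspace of a field of endomorphisms. The proof rests on a $p$-adic transcendence theorem in which a subgroup of the reduction takes the place of a lattice of periods.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over $\Q$ and let $p$ be a prime. Each complement $W$ to the space $F^1$ of holomorphic forms in $H=\hdr(A/\Q)\otimes\Qpb$ determines a cyclotomic height pairing
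\[
h_W: A(\Q)\times A^\vee(\Q)\to\Qpb .
\]
For a Jacobian this is the pairing of Coleman and Gross~\cite{CG89}. Besser~\cite{Bes22} extended their definition to bad reduction by means of Vologodsky integration, and identified the result, for semi-stable curves, with the pairing of Nekov\'a\v r~\cite{Nek93}.

The main open question about these pairings is their non-degeneracy, conjectured by Schneider~\cite{Sch82} for good ordinary reduction and the unit root splitting. Bertrand~\cite{Ber82} proved non-vanishing for elliptic curves with complex multiplication, and Burungale and Disegni~\cite{BD20} proved generic non-vanishing in CM families. Comparing the two splittings given by Frobenius shows that heights on supersingular elliptic curves are non-zero~\cite{Kob13}, and more generally that one of two heights is non-zero~\cite{BPS18,AKS26}. This does not decide whether the unit root pairing vanishes identically, a question recorded as open in~\cite{AKS26}.

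For the $p$-adic regulator of a number field, Waldschmidt~\cite{Wal81} proved that the rank is at least half of the value predicted by Leopoldt. We prove a theorem of this kind for heights.

To state it, fix a finite extension of $\Q_p$ over which $A$ is semi-stable, and let $\phi$ be the resulting linear Frobenius on $H$. It gives a decomposition by weights $H=H_0\oplus H_1\oplus H_2$. Let $E\subset\End(A)\otimes\Q$ be a subfield, possibly $\Q$, and let $\lambda:E\to\Qpb$ be an embedding. A subscript $\lambda$ denotes the subspace on which $E$ acts through $\lambda$, after extension of scalars to $\Qpb$. We call $W$ \emph{admissible} if it is an $E$-stable complement to $F^1$ and $W_\lambda$ is the sum of $H_{0,\lambda}$ and of some of the eigenspaces of $\phi$ on $H_{1,\lambda}$. For semi-stable ordinary reduction the unit root subspace is admissible, and it gives the canonical height of Mazur and Tate~\cite{MT83,IW03}. For good ordinary reduction this is also Schneider's height.

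\begin{theorem}\label{main}
Let $W$ be admissible and put $a=\dim A/[E:\Q]$. Let $\Gamma\subset A(\Q)\otimes\Q$ and $X\subset A^\vee(\Q)\otimes\Q$ be $E$-subspaces of dimensions $r$ and $r'$, and let $\rho$ be the rank of $h_W$ on $\Gamma_\lambda\times X_\lambda$.
\begin{enumerate}
\item If the N\'eron--Tate pairing between $\Gamma\otimes\mathbb R$ and $X\otimes\mathbb R$ is perfect, then
\[
\rho\ge (r-a)/2 .
\]
\item If $\End(A_{\Qb})\otimes\Q=E$, then $(r-\rho)(r'-\rho)\le(\rho+a)^2$.
\end{enumerate}
\end{theorem}

The hypothesis of the first part holds for the full Mordell--Weil groups. Together with the case $r=1$ of the second part, this gives the following.

\begin{corollary}
\begin{enumerate}
\item Suppose that $A$ has dimension $g$, rank $r$ and semi-stable ordinary reduction at $p$. Then the canonical $p$-adic height pairing has rank at least $(r-g)/2$. If $\End(A_{\Qb})=\Z$ and $r>g^2$, its kernel contains no rational point of infinite order.
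\item Let $A_f$ be the abelian variety of a newform of weight two, and suppose that $A_f(\Q)\otimes\Q$ has dimension at least $2$ over the Hecke field. Then the $\lambda$-component of $h_W$ is non-zero for every $p$, every $\lambda$ and every admissible $W$.
\end{enumerate}
\end{corollary}

We do not prove Schneider's conjecture. In particular we get nothing when $r=a$, for instance for an elliptic curve of rank one. A zero height there would give equality in Theorem~\ref{dimthm}, the same borderline at which the four exponentials problem sits. (A proof of the algebraic independence of $p$-adic logarithms of algebraic numbers has recently been announced, see~\cite{Fen26}. That statement concerns the multiplicative group, and it is not used here.)

The proof uses a $p$-adic form of Waldschmidt's algebraic subgroup theorem~\cite{Wal83,Wal88}. Over $\mathbb C$ that theorem improves when the analytic subgroup contains periods. The $p$-adic exponential has no periods, and the usual $p$-adic theorem does not distinguish an admissible $W$ from an arbitrary one. Theorem~\ref{dimthm} restores the missing contribution. The argument has two ingredients.
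\begin{enumerate}
\item The Coleman--Gross projection is described by Frobenius and monodromy, as in~\cite{Bes22}. It follows that the differentials computing $h_W$ vanish in the rigid cohomology of a semi-abelian subvariety $C$ of the reduction.
\item Such differentials have overconvergent primitives on the tube of $C$. Their common zeros contain lifts of all prime-to-$p$ torsion points of $C$, and these points do the work of periods.
\end{enumerate}
The other tools are standard in transcendence theory. They are Laurent's interpolation determinants~\cite{Lau91}, Philippon's zero estimate~\cite{Phi86}, division points as in~\cite{Wus89}, and Harder--Narasimhan filtrations as in~\cite{FW94,FN14}. For $\lambda$-components of logarithms, rather than of heights, see~\cite{BSW26}.

In Section~2 we recall the pairing and construct $C$. Section~3 contains the estimates for division points, and Section~4 the transcendence theorem. Theorem~\ref{main} is deduced in Section~5. We fix $\Qb\subset\Qpb$ throughout, and analytic spaces are those of Berkovich.

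\section{The height pairing}

Let $S$ be a semi-abelian variety over a finite extension $L$ of $\Q_p$, with a semi-abelian model over $\OO_L$. Write $S_s$ for its special fiber, $T_s$ for the maximal torus of $S_s$, and $B=S_s/T_s$. Cohomology will have coefficients in $\Qpb$. For a semi-abelian subvariety $C\subset S_s$, possibly defined over a larger finite field, there is a specialization map
\[
\spe_C:\hdr(S)\to\hrig(S_s)\to\hrig(C),
\]
which is surjective and is functorial in the pair $(S,C)$.

We recall Frobenius and monodromy on $\hdr(S)$ from~\cite{Ray94,CI99}. Analytically, $S$ is the quotient by a lattice $\Lambda$ of a semi-abelian variety with good reduction $S_s$. Valuations give a map $\nu:\Lambda\otimes\Q\to X_*(T_s)\otimes\Q$, which is bijective when $S$ is abelian. The weight decomposition $\hdr(S)=H_0\oplus H_1\oplus H_2$ has the following properties.
\begin{enumerate}
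\item The map $\spe_{S_s}$ commutes with Frobenius and has kernel $H_0=\Hom(\Lambda,\Qpb)$. It identifies $H_1$ with $\hrig(B)$.
\item The map $\spe_{T_s}$ identifies $H_2$ with $X^*(T_s)\otimes\Qpb$.
\item The monodromy $N$ kills $H_0\oplus H_1$, and $N:H_2\to H_0$ is the transpose of $\nu$, up to a non-zero scalar.
\end{enumerate}

Now let $S$ be an extension of $A$ by a split torus $T$ over $\Q$. Then $S$ and $A$ have the same $\Lambda$ and the same $B$. Hence $H_2\cap\ker N$ is a complement to $\hdr(A)$ in $\hdr(S)$. It is the kernel of the unique retraction
\[
\Psi:\hdr(S)\to\hdr(A)
\]
that commutes with Frobenius and monodromy. For a character $\chi$ of $T$ there is a unique invariant form $\omega_\chi$ on $S$ which restricts to $d\chi/\chi$ on $T$ and satisfies $\Psi(\omega_\chi)\in W$.

A point $Q\in A^\vee(\Q)$ corresponds to an extension $S_Q$ of $A$ by $\gm$, and we write $\omega_Q$ for the resulting form. For each prime $q$ the valuation on $\Q_q^\times$ extends uniquely to a continuous homomorphism $\ord_q:S_Q(\Q_q)\to\Q$, whose kernel is the maximal compact subgroup.

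\begin{definition}
Let $P\in A(\Q)$ and let $x\in S_Q(\Q)$ lie above $P$. With the branch $\log p=0$, put
\[
h_W(P,Q)=\int_0^x\omega_Q-\sum_{q\ne p}\ord_q(x)\log q .
\]
\end{definition}

The integral is the Vologodsky integral. Here it is the homomorphism $S_Q(\Q_p)\to\Qpb$ which equals $\log$ on $\Q_p^\times$ and $\omega_Q\circ\log$ on compact subgroups. The value does not depend on $x$. For a Jacobian, $\omega_Q$ pulls back to a differential of the third kind on the curve, and $\Psi$ is the Coleman--Gross projection by~\cite[Section~5]{Bes22}. So, up to sign, this is the pairing studied there.

A multiple of any $P\in A(\Q)$ has a lift $x\in S(\Q)$ lying in the maximal compact subgroup of $S(\Q_q)$ for every prime $q$, including $p$. Indeed, the finitely many non-zero valuations can be removed by an element of $T(\Q)$. We call such a lift \emph{normalized}. If $\chi$ pushes $S$ out to $S_Q$ and $x$ is a normalized lift of $P$, then
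\begin{equation}\label{hlog}
h_W(P,Q)=\omega_\chi(\log x).
\end{equation}
Since $W$ is $E$-stable, functoriality gives $h_W(eP,Q)=h_W(P,e^\vee Q)$ for $e\in E$. The pairing is therefore the orthogonal sum of its components for the embeddings of $E$.

\begin{proposition}\label{propC}
Suppose that an order $\OO\subset E$ acts on $S$ compatibly with its action on $A$. Suppose that $W$ is admissible and that the eigenvalues of $\phi$ on $H_{1,\lambda}$ lie in $\lambda(E)$. Then there is an $\OO$-stable semi-abelian subvariety $C\subset S_s$ with
\[
(\ker\spe_C)_\lambda=\Psi^{-1}(W)_\lambda .
\]
In particular, $\spe_C$ maps $F^1\hdr(A)_\lambda$ isomorphically onto $\hrig(C)_\lambda$.
\end{proposition}

\begin{proof}
Extensions of abelian varieties by tori over a finite field split up to isogeny. So $S_s$ contains a unique abelian subvariety $B'$ mapping isogenously onto $B$. Let $\pi$ be its Frobenius endomorphism. Choose $f\in\OO[t]$ such that $\lambda(f)$ has simple roots, namely the eigenvalues of $\phi$ on $W_\lambda\cap H_1$. Let $T'\subset T_s$ be the subtorus with rational cocharacter space $\nu(\Lambda\otimes\Q)$, and put
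\[
C=T'+f(\pi)B' .
\]
This is $\OO$-stable. The kernel of $\spe_C$ is graded by weight and contains $H_0$. Its part of weight $2$ is the annihilator of the image of $\nu$, which is $\ker\Psi$. Its part of weight $1$ is the kernel of $f(\pi)^*$, whose $\lambda$-component is $W_\lambda\cap H_1$. This proves the first assertion. The second follows because $\hrig(C)_\lambda=\hdr(A)_\lambda/W_\lambda$.
\end{proof}

\section{Division points on an analytic subgroup}

Let $G$ be a connected commutative algebraic group over $\Qb$. Its quotient $S$ by the maximal vector subgroup is semi-abelian, and $\hdr(G)=\hdr(S)$. We write $G_s$ for the reduction $S_s$, taken over $\overline{\mathbb F}_p$. We write $b(\cdot)$ for the rank of the $\ell$-adic Tate module of a group, where $\ell\ne p$.

\begin{definition}
A \emph{triple} $(G,\Gamma,C)$ consists of $G$ as above, a semi-abelian subvariety $C\subset G_s$, and a finitely generated group $\Gamma\subset G(\Qb)$ contained in a compact subgroup of $G(L)$ for some finite $L/\Q_p$. Let $\ww\subset\Lie G\otimes\Qpb$ be the annihilator of the space of invariant forms $\omega$ satisfying
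\begin{equation}\label{forms}
\spe_C(\omega)=0,\qquad \omega(\log\Gamma)=0 .
\end{equation}
Thus $\ww$ is spanned by $\log\Gamma$ and the image of $\hrig(C)^*$. Put
\[
d=\dim G,\qquad \delta=\dim\ww,\qquad u=\rk\Gamma+b(G),\qquad w=\rk\Gamma+b(C).
\]
\end{definition}

Fix a triple with $d>0$. The group $G$ is an extension of an abelian variety $A_G$ by a product of copies of $\gm$ and $\ga$. Compactifying each copy to $\mathbb P^1$ gives a projective compactification $\overline G\to A_G$, see~\cite{Ser79}. Fix an embedding $\overline G\subset\mathbb P^e$, and let $\htt$ be the absolute logarithmic height.

Let $F$ be a number field over which these data and the points of $\Gamma$ are defined. Let $L\supset F$ be a finite extension of $\Q_p$, with uniformizer $\varpi$, over which $S$ has a semi-abelian model $\mathcal S$ and over which $C$ and $\ww$ are defined. Fix a compact open subgroup $U\subset G(L)$ which reduces to zero in $G_s$ and which $\log$ maps isomorphically onto an $\OO_L$-lattice.

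Passing to a subgroup of finite index, we assume that $\Gamma\subset U$. Then $\Gamma$ is free, say with basis $(\gamma_i)$. For an integer $M\ge2$ prime to $p$ put
\[
\Sigma_M=\Big\{x\in G(\Qb):\ Mx=\sum n_i\gamma_i\ \text{ with integers } 0\le n_i<dM\Big\}.
\]
This set is stable under $\operatorname{Gal}(\Qb/F)$. Constants below may depend on all the data just fixed, but not on $M$.

\begin{lemma}\label{heights}
We have $\htt(x)=O(\log M)$ for $x\in\Sigma_M$. The torsion points of order prime to $p$ lie in a compact subset $\mathcal K$ of $G_L^{\an}$.
\end{lemma}

\begin{proof}
The image $\bar x$ of $x$ in $A_G$ has bounded N\'eron--Tate height. It remains to bound the height with respect to the boundary $\overline G-G$, which is relatively ample.

The map $G\to A_G$ has sections on the members of a finite open cover, and $A_G$ is proper. So for each place $v$ of $F$ there is a set-theoretic section $\sigma_v$ on $\overline F_v$-points whose image is bounded, and is integral for almost all $v$. Put $\varphi_v(x)=x-\sigma_v(\bar x)$. This is a point of the linear part of $G$, with multiplicative coordinates $t_j(x)$ and additive coordinates $z_j(x)$. Up to a bounded function, zero for almost all $v$, the local height for the boundary is
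\[
\sum_j\big|\log|t_j(x)|_v\big|+\sum_j\log^+|z_j(x)|_v .
\]

The defects $\varphi_v(x+y)-\varphi_v(x)-\varphi_v(y)$ are bounded, and are integral for almost all $v$. For $x\in\Sigma_M$, the element $M\varphi_v(x)-\sum n_i\varphi_v(\gamma_i)$ is a signed sum of $O(M)$ defects. Hence
\[
\big|\log|t_j(x)|_v\big|\le c_v,\qquad \log^+|z_j(x)|_v\le c_v+\log^+|1/M|_v ,
\]
with $c_v=0$ for almost all $v$. Summing over $v$ gives the first assertion. At places above $p$ the bounds are independent of $M$, which gives the second.
\end{proof}

The next proposition is where $C$ enters.

\begin{proposition}\label{leaf}
There are a closed analytic subspace $Y$ of dimension $\delta$ in an open subset of $G_L^{\an}$, and a compact set $Z\subset Y$, with the following property. For every $M$ prime to $p$, the set $\Sigma_M$ is covered by $M^{u-w}$ translates of $Z(\Qpb)$ by points of $G[M]$.
\end{proposition}

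\begin{proof}
Embed $\mathcal S$ in a projective $\OO_L$-scheme as the complement of a Cartier divisor, with local equation $z=0$. Let $\overline C$ be the closure of $C$. Fix $\eta\in|\Qpb^\times|$ with $|\varpi|<\eta<1$, and write $[\,\cdot\,]_\eta$ for closed tubes of radius $\eta$.

By definition~\cite{Ber97}, $\hrig(C)$ is the cohomology of the overconvergent de Rham complex on the open tube of $\overline C$. On the compact tube $[\overline C]_\eta$, the cohomology of this complex is the direct limit, as $\theta\to1^-$, of the de Rham cohomology of
\[
V_\theta=\{x\in[\overline C]_\eta:\ |z(x)|\ge\theta\}\subset S_L^{\an}.
\]
Let $\omega_1,\dots,\omega_{d-\delta}$ be a basis, defined over $L$, of the forms~\eqref{forms}. Their classes in $\hdr(S)$ vanish on some $V_\theta$ with $\theta<1$. So on the inverse image of $V_\theta$ in $G_L^{\an}$ there are analytic functions $f_j$ with $df_j=\omega_j$ and $f_j(0)=0$.

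Let $Y$ be the common zero locus of the $f_j$ over the interior of $V_\theta$. It is smooth of dimension $\delta$, because the $\omega_j$ are independent at every point. Since $|\varpi|<\eta$ and $\theta<1$, the interior of $V_\theta$ contains $[C]_{|\varpi|}$.

The tube $[C]_\eta$ is a subgroup contained in $V_\theta$. It is geometrically connected: after extending $L$, it has a smooth formal model whose special fiber is an affine bundle over $C$. Its inverse image in $G_L^{\an}$ is therefore a geometrically connected group. On this group $f_j(x+y)-f_j(x)-f_j(y)$ has zero differential, so $f_j$ is a homomorphism. It follows that $f_j$ kills the torsion of this group and equals $\omega_j\circ\log$ on $U$.

For $M$ prime to $p$, the group $C[M]$ lifts to unramified points of $\mathcal S$. These lie in $[C]_{|\varpi|}$, and they lift uniquely to a subgroup $C_M\subset G[M]$. Multiplication by $M$ is bijective on $U$, and we let $\frac1M\Gamma$ denote the inverse image of $\Gamma$ in $U$. By the previous paragraph, $C_M+\frac1M\Gamma\subset Y$. By Lemma~\ref{heights}, all these groups lie in one compact subset of $G_L^{\an}$. Let $Z$ be the intersection of that subset with $Y$ and with the inverse image of $[C]_{|\varpi|}$. Then $Z$ is compact. Finally, $\Sigma_M\subset G[M]+\frac1M\Gamma$, and $C_M$ has index $M^{b(G)-b(C)}=M^{u-w}$ in $G[M]$.
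\end{proof}

In the next lemma, forms are evaluated on homogeneous coordinates of maximum norm $1$.

\begin{lemma}\label{small}
Let $m>\delta$ be a real number. There are $c,c'>0$ such that
\begin{equation}\label{detbound}
\log\big|\det\big(P_i(x+y_j)\big)_{i,j\le J}\big|\le -cJ^{1+1/m}+c'JD
\end{equation}
whenever $x\in\mathcal K(\Qpb)$, $y_1,\dots,y_J\in Z(\Qpb)$, and $P_1,\dots,P_J$ are forms of degree $D\ge1$ on $\mathbb P^e$ with coefficients in $\overline\Z_p$.
\end{lemma}

\begin{proof}
We use the following remark repeatedly. Suppose that the points are divided into $k$ groups, and that~\eqref{detbound} holds for every minor whose points lie in a single group. By Laplace expansion and the convexity of $J^{1+1/m}$, it then holds for the whole determinant with $ck^{-1/m}$ in place of $c$.

We first remove $x$. There are finitely many tuples $\Phi_\alpha$ of bihomogeneous polynomials such that, at each $(x,y)\in G\times G$, every $\Phi_\alpha(x,y)$ either is zero or represents $x+y$, and at least one is non-zero. By compactness, $\max_\alpha\|\Phi_\alpha(x,y)\|$ is bounded away from zero for $x\in\mathcal K$ and $y\in Z$. Group the $y_j$ according to an index $\alpha$ attaining this maximum. Within a group, $P_i(x+y_j)$ is the value at $y_j$ of the form $P_i(\Phi_\alpha(x,\cdot))$, times a factor of size at most $\exp(O(D))$ which is independent of $i$. This form has degree $O(D)$ and coefficients of size at most $\exp(O(D))$. So it suffices to treat $x=0$.

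Let $y\in Z$. Choose a strictly affinoid neighborhood of $y$ in $Y$ on which one coordinate, say $X_0$, is invertible. Write its algebra as a quotient of a Tate algebra, and let $R$ be the image of the unit ball. Then $R/\varpi$ has dimension $\delta$. The space $Y$ has no boundary, so $y$ is an interior point of this affinoid. By~\cite[Section~2.5]{Ber90}, this means that
\[
\mathfrak m=\{f\in R:\ |f(y)|<1\}
\]
is a maximal ideal. On a neighborhood of $y$, a finite set of generators of $\mathfrak m$ is bounded by some $\epsilon<1$. Finitely many such neighborhoods cover $Z$, so we may assume that all $y_j$ lie in this one.

By Nakayama's lemma and the Hilbert--Samuel theorem for $R/\varpi$, there is $c_0$ such that the $\OO_L$-module $R/\mathfrak m^k$ has at most $c_0k^m$ generators for all $k\ge0$. After multiplication by $\varpi^{O(D)}$, the functions $P_i/X_0^D$ lie in $R\otimes\overline\Z_p$. Take $k=\lfloor(J/2c_0)^{1/m}\rfloor$. The matrix of their values is then the sum of an integral matrix of rank at most $J/2$ and a matrix with entries of size at most $\epsilon^k$. Its determinant has size at most $\epsilon^{kJ/2}$, and~\eqref{detbound} follows.
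\end{proof}

\section{The dimension inequality}

Let $(G,\Gamma,C)$ be a triple and $G'\subset G$ a connected algebraic subgroup. It carries the triple $(G',\Gamma\cap G',C')$, where $C'$ is the largest semi-abelian subvariety of $G'_s$ mapping into $C$. The quotient $G/G'$ carries the triple given by the images of $\Gamma$ and $C$. We write $u(G')$, $u(G/G')$, and so on, for their invariants.

The invariants $d$ and $u$ are additive for $G'$, $G$ and $G/G'$. So is $w$, because the rational Tate module of $G_s$ is the space of inertia invariants in that of $G$ (over a sufficiently large $L$), and taking invariants is left exact. The space $\ww(G)$ maps onto $\ww(G/G')$, and the kernel contains $\ww(G')$. Hence
\begin{equation}\label{super}
\delta(G)\ge\delta(G')+\delta(G/G').
\end{equation}

We call $u/d$ the \emph{slope} of a non-zero triple. We call the triple \emph{balanced} if no non-zero connected subgroup has larger slope, or equivalently if no non-zero quotient has smaller slope.

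\begin{theorem}\label{dimthm}
A balanced triple satisfies $\delta u\ge wd$.
\end{theorem}

For $C=0$ this is a form of the $p$-adic algebraic subgroup theorem of Waldschmidt. We use the following case of Philippon's zero estimate.

\begin{theorem}[{\cite[Th\'eor\`eme~2.1]{Phi86}}]\label{zero}
There is $c_1\ge1$, depending only on $G\subset\mathbb P^e$, with the following property. Let $\Sigma\subset G(\Qb)$ be a finite set containing $0$. Suppose that a form of degree $D\ge1$ vanishes on all sums of $d$ elements of $\Sigma$, but not on $G$. Then there is a connected algebraic subgroup $G'\ne G$ such that the image of $\Sigma$ in $G/G'$ has at most $c_1D^{\dim G/G'}$ elements.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{dimthm}]
Suppose that $\delta u<wd$. Then $u\ge w>0$, and we can choose $m>\delta$ with
\begin{equation}\label{choice}
w/m>u/d .
\end{equation}
Keep the notation of Section~3. Let $M$ be large and prime to $p$, and put $D=\lfloor M^{u/d}/2c_1\rfloor$.

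We claim that a form of degree $D$ which vanishes on $\Sigma_M$ vanishes on $G$. Let $\Sigma$ be defined like $\Sigma_M$, but with $0\le n_i<M$. Sums of $d$ elements of $\Sigma$ lie in $\Sigma_M$. Let $G''\neq0$ be the quotient of $G$ by a connected subgroup, with invariants $d''$ and $u''$, and let $\Gamma''$ be the image of $\Gamma$. Connected groups are divisible, so $G[M]$ maps onto $G''[M]$. Thus the image of $\Sigma$ is a union of cosets of $G''[M]$. Multiplication by $M$ takes this image onto a set with at least $M^{\rk\Gamma''}$ elements. Since the triple is balanced, the image therefore has at least
\[
M^{u''}\ge M^{ud''/d}>c_1D^{d''}
\]
elements. Theorem~\ref{zero} gives the claim.

Choose monomials $P_1,\dots,P_J$ giving a basis of the forms of degree $D$ modulo the ideal of $\overline G$. Then $J\gg D^d\gg M^u$ and $\log J=O(\log M)$. By the claim there are $x_1,\dots,x_J\in\Sigma_M$ such that, for a choice of algebraic homogeneous coordinates,
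\[
\Delta=\det\big(P_i(x_j)\big)\ne0 .
\]

Let $F'/F$ be a finite Galois extension containing these coordinates. For a place $v$ of $F'$ put $\Delta_v=|\Delta|_v/\prod_j\|x_j\|_v^D$, and give $v$ its usual weight $n_v=[F'_v:\Q_v]/[F':\Q]$. The product formula and Lemma~\ref{heights} give
\begin{equation}\label{lower}
\sum_v n_v\log\Delta_v=-D\sum_j\htt(x_j)\ge-O(JD\log M).
\end{equation}
We have $\Delta_v\le1$ at finite places and $\Delta_v\le J!$ at infinite ones.

Let $\mathfrak p$ be the place of $F$ induced by $F\subset L$. A place $v$ above $\mathfrak p$ is obtained from the fixed $p$-adic place by some $\sigma\in\operatorname{Gal}(F'/F)$, and the points $\sigma x_j$ again lie in $\Sigma_M$. Proposition~\ref{leaf} divides them into at most $M^{u-w}$ groups, to each of which Lemma~\ref{small} applies. By the remark at the start of the proof of that lemma,
\[
\log\Delta_v\le-cJ\big(J/M^{u-w}\big)^{1/m}+c'JD\le-c_2JM^{w/m}+c'JD
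\]
for a constant $c_2>0$. The places above $\mathfrak p$ have total weight at least $1/[F:\Q]$. Comparing with~\eqref{lower} and dividing by $J$, we find
\[
M^{w/m}\ll D\log M\ll M^{u/d}\log M .
\]
For large $M$ this contradicts~\eqref{choice}.
\end{proof}

\begin{corollary}\label{filtration}
Every non-zero triple has a filtration $0=G_0\subsetneq\dots\subsetneq G_l=G$ by connected subgroups with the following properties, where $d_i,u_i,w_i$ are the invariants of $G_i/G_{i-1}$.
\begin{enumerate}
\item The slopes $u_i/d_i$ are strictly decreasing.
\item Each $G_i$ is stable under every isogeny $G\to G$ which maps $\Gamma$ into itself.
\item If all $u_i$ are positive, then $w-\delta\le\sum_i w_i(u_i-d_i)/u_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
For connected subgroups $G'$ and $G''$ we have
\[
u(G'+G'')+u\big((G'\cap G'')^0\big)\ge u(G')+u(G''),
\]
and equality holds for $d$ in place of $u$. Only finitely many slopes occur. It follows that there is a unique largest subgroup $G_1$ of maximal slope. Define $G_2/G_1$ in the same way inside $G/G_1$, and continue. The successive quotients are balanced and their slopes strictly decrease.

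An isogeny as in (2) preserves the dimension of a subgroup and does not decrease $u$. So it preserves $G_1$, and by induction every $G_i$. Finally, \eqref{super} and Theorem~\ref{dimthm} give $\delta\ge\sum w_id_i/u_i$, which is (3).
\end{proof}

\section{End of the proof}

We return to the situation of Theorem~\ref{main}, and first enlarge $E$. View $E$ inside $\Qb$ through $\lambda$, and let $E'$ be the extension generated by the eigenvalues of $\phi$ on $H_{1,\lambda}$. A basis of $E'/E$ makes $E'$ act on $A^{[E':E]}$ up to isogeny. Replace $A,\Gamma,X,W$ by their $[E':E]$-th powers, $E$ by $E'$, and $\lambda$ by the inclusion of $E'$. The $\lambda$-components are unchanged, so $W$ remains admissible and $r,r',a,\rho$ keep their values. The hypothesis of part (1) is preserved. The hypothesis of part (2) implies that the new $A$ has no $E$-stable abelian subvariety over $\Qb$ other than $0$ and $A$, and this is all we shall use of it.

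Put $n=[E:\Q]$ and $\OO=E\cap\End(A)$. Since $\Lie A$ is an $E$-vector space, $\dim(\Lie A)_\lambda=a$. The first de Rham or rigid cohomology of a semi-abelian variety with an action of $\OO$ is free over $E\otimes\Qpb$, because endomorphisms have rational traces on it. We use this below without comment.

Choose a free $\OO$-submodule of $A^\vee(\Q)$ spanning $X$, and let $T$ be the torus with this character group. Let $S$ be the corresponding extension of $A$ by $T$. The ring $\OO$ acts on $S$. Choose a free $\OO$-module $\Gamma_0\subset S(\Q)$ of normalized lifts, mapping isomorphically onto a lattice in $\Gamma$. Lift $\Gamma_0$ in an $\OO$-linear way, $\gamma\mapsto\gamma^\natural$, to the universal vectorial extension $S^\natural$ of $S$. Embed it in
\[
G^\natural=S^\natural\times(\Gamma_0\otimes_\Z\ga)\qquad\text{by}\qquad\gamma\mapsto(\gamma^\natural,\gamma\otimes1).
\]

Over $\Qb$, the vector group $V=\ker(G^\natural\to S)$ is a sum of eigenspaces $V_\tau$, one for each embedding $\tau$ of $E$. Each has dimension $r+a$. We divide by only one of them:
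\[
G=G^\natural/V_\lambda .
\]
With $C$ as in Proposition~\ref{propC}, we get a triple $(G,\Gamma_0,C)$ on which $\OO$ acts. By that proposition $b(C)=na$. Hence
\begin{equation}\label{values}
u=n(r+r'+2a),\qquad u-d=r+a,\qquad w=n(r+a).
\end{equation}

\begin{lemma}\label{kernel}
We have $r-\rho\le w-\delta$.
\end{lemma}

\begin{proof}
The space $\ww$ is $E$-stable, and each component $\ww_\tau$ has dimension at most $r+a$. For $\tau=\lambda$ we have $(\Lie G)_\lambda=(\Lie S)_\lambda$, of dimension $r'+a$. By Proposition~\ref{propC}, the invariant forms in this component which are killed by $\spe_C$ are the $\omega_\chi$ with $\chi\in X_\lambda$. By~\eqref{hlog}, those which also kill $\log\Gamma_0$ form a space of dimension $r'-\rho$. So $\dim\ww_\lambda=a+\rho$, and $\delta\le(n-1)(r+a)+a+\rho=w-(r-\rho)$.
\end{proof}

Let $G'\subset G$ be a connected $\OO$-stable subgroup, with images $S'\subset S$ and $A'\subset A$. Define $r_1,t_1,a_1,b_1$ by
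\[
\rk(\Gamma_0\cap G')=nr_1,\qquad\dim(S'\cap T)=nt_1,
\]
\[
\dim(\Lie A')_\lambda=b_1,\qquad 2\dim A'=n(a_1+b_1).
\]
Thus $u(G')=n(r_1+t_1+a_1+b_1)$. The numbers $a_1$ and $b_1$ may differ, since $A'$ need not be defined over $\Q$.

\begin{lemma}\label{subgroups}
The following hold.
\begin{enumerate}
\item $u(G')-d(G')\le r_1+a_1$.
\item $w(G')\le n(r_1+b_1)$.
\item The kernel of the restriction map $X\to(A')^\vee(\Qb)\otimes\Q$ has $E$-dimension at least $r'-t_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\widetilde G$ be the inverse image of $G'$ in $G^\natural$. It is an extension of $S'$ by a vector group, so it contains all torsion points of $G^\natural$ lying over $S'$. Torsion is Zariski dense in $(S')^\natural$, because it is dense in $S'$ and $(S')^\natural$ has no non-zero homomorphism to $\ga$. Hence $\widetilde G$ contains $(S')^\natural$. The Lie algebra of this subgroup is dual to $\hdr(S')$, so each of its components has dimension $t_1+a_1+b_1$.

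The projection to $\Gamma_0\otimes\ga$ kills $(S')^\natural$, while the image of $\widetilde G$ contains $(\Gamma_0\cap G')\otimes\ga$. Therefore, for $\tau\ne\lambda$,
\[
\dim(\Lie G')_\tau=\dim(\Lie\widetilde G)_\tau\ge r_1+t_1+a_1+b_1 .
\]
The remaining component $(\Lie G')_\lambda=(\Lie S')_\lambda$ has dimension $t_1+b_1$. Adding up the components gives (1).

(2) Let $C'\subset G'_s$ be as in Section~4. The map $C'\to C$ has finite kernel, so $\hrig(C')^*_\lambda$ injects into $\hrig(C)^*_\lambda$. By Proposition~\ref{propC}, the latter maps isomorphically onto $(\Lie A)_\lambda$. The composite factors through $(\Lie A')_\lambda$. Thus $b(C')\le nb_1$.

(3) The characters of $T$ which are trivial on $S'\cap T$ form a group of rank $n(r'-t_1)$. For such a character, the image of $S'$ in the push-out of $S$ splits that extension over $A'$. So the corresponding point of $A^\vee$ restricts to zero on $A'$.
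\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Corollary~\ref{filtration} to $(G,\Gamma_0,C)$. Non-zero elements of $\OO$ are isogenies of $G$, so the $G_i$ are $\OO$-stable.

All $u_i$ are positive. Otherwise $u_l=0$, so that $G'=G_{l-1}$ has $u(G')=u$. This forces $A'=A$, $a_1=a$ and $r_1=r$. Then Lemma~\ref{subgroups}(1) and~\eqref{values} give $d(G')\ge d$, which is false.

Put $k_i=u_i-d_i$ and $k=\sum k_i=r+a$. The ratios $k_i/u_i$ are strictly decreasing. By Lemma~\ref{kernel} and Corollary~\ref{filtration},
\begin{equation}\label{final}
r-\rho\le\sum_i w_i\,\frac{k_i}{u_i}.
\end{equation}

For part (1) we have $r'=r$, so $u=2nk$ and $w=nk$. Let $G'$ be one of the $G_j$. The image of $\Gamma_0\cap G'$ in $A$ lies in $A'$. It is therefore orthogonal, for the N\'eron--Tate pairing, to the kernel in Lemma~\ref{subgroups}(3). This pairing is perfect, so $r_1+(r-t_1)\le r$, that is, $r_1\le t_1$. The other two parts of the lemma now give
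\[
w(G')+n\big(u(G')-d(G')\big)\le n(2r_1+a_1+b_1)\le u(G').
\]
In other words $\sum_{i\le j}w_i\le\sum_{i\le j}(u_i-nk_i)$ for every $j$, and equality holds for $j=l$. Since $k_i/u_i$ decreases, summation by parts followed by the Cauchy--Schwarz inequality yields
\[
\sum_i w_i\frac{k_i}{u_i}\le\sum_i(u_i-nk_i)\frac{k_i}{u_i}
=k-n\sum_i\frac{k_i^2}{u_i}\le k-\frac{nk^2}{u}=\frac{r+a}{2}.
\]
By~\eqref{final}, $\rho\ge(r-a)/2$.

For part (2) take $G'=G_1$, so that $A'$ is $0$ or $A$. If $A'=0$, then $r_1=a_1=0$, and $k_1\le0$ by Lemma~\ref{subgroups}(1). If $A'=A$, then $a_1=b_1=a$, and $t_1=r'$ by Lemma~\ref{subgroups}(3), so
\[
\frac{k_1}{u_1}\le\frac{r_1+a}{n(r_1+r'+2a)}\le\frac{r+a}{n(r+r'+2a)}=\frac ku .
\]
In both cases $k_1/u_1\le k/u$. As the ratios strictly decrease, this forces $l=1$. Then~\eqref{final} reads
\[
(r-\rho)(r+r'+2a)\le(r+a)^2 ,
\]
which rearranges to $(r-\rho)(r'-\rho)\le(\rho+a)^2$.
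\end{proof}

\end{document}
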